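\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{thmd}{Theorem~D}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{uremark}{Remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{Im}
\DeclareMathOperator{\dl}{Dl}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fn}{Fn}

\renewcommand{\mid}{\mathrel{|}\allowbreak}
\renewcommand{\restriction}{\mathbin\upharpoonright}

\newcommand{\s}{\subseteq}
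\newcommand{\br}{\blacktriangleright}
\newcommand{\sd}{\mathbin\triangle}
\newcommand{\pw}{\mathcal P}
\newcommand{\ns}{\mathrm{NS}}
\newcommand*{\axiomfont}[1]{\textsf{\textup{#1}}}
\newcommand{\zf}{\axiomfont{ZF}}
\newcommand{\zfc}{\axiomfont{ZFC}}
\newcommand{\gch}{\axiomfont{GCH}}
\newcommand{\ch}{\axiomfont{CH}}

\title{Automorphisms modulo bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rudin showed that the continuum hypothesis yields nontrivial automorphisms of $\pw(\omega)/[\omega]^{<\omega}$,
and the analogue of his theorem is known to hold at inaccessible cardinals.
We settle the case of successor cardinals. Here $\gch$ does not decide the matter,
and the constructible universe turns out to lie on the rigid side.

\medskip

\textbf{Theorem.} Assume $V=L$, and let $\kappa$ be a successor cardinal.
Then every automorphism of $\pw(\kappa)/[\kappa]^{<\kappa}$ is trivial,
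as is every isomorphism between quotients of $\pw(\kappa)$ by $\kappa$-complete ideals.
After adding one Cohen subset of $\kappa$, the algebra $\pw(\kappa)/[\kappa]^{<\kappa}$ has a nowhere trivial automorphism.
\end{abstract}

\maketitle

\section{Introduction}

For an ideal $I$ over a set $X$, the quotient $\pw(X)/I$ is the Boolean algebra of subsets of $X$ under inclusion modulo $I$.
We denote the class of a set $A$ by $[A]_I$, or just by $[A]$.
The simplest way to obtain an isomorphism between two such algebras is to move the points of the underlying sets.

\begin{defn}
An isomorphism $\pi:\pw(X)/I\rightarrow\pw(Y)/J$ is \emph{trivial on} a set $Z\s X$ iff there is an injection $e$ from a subset of $Z$ into $Y$ such that
$$\pi([A]_I)=[e[A]]_J\text{ for all }A\s Z.$$
It is \emph{trivial} iff it is trivial on $X$, and \emph{nowhere trivial} iff it is trivial only on sets from $I$.
\end{defn}

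By a theorem of Rudin \cite{Rudin}, $\ch$ implies that $\pw(\omega)/[\omega]^{<\omega}$ has nontrivial automorphisms.
Shelah \cite{Proper} showed that it is consistent that there are none,
and Shelah and Stepr\=ans \cite{SS88} derived the same conclusion from the proper forcing axiom.
These results set the pattern for the subject: $\ch$ produces automorphisms, and forcing axioms eliminate them.

This paper is about the higher analogue $\pw(\kappa)/[\kappa]^{<\kappa}$, for a regular uncountable cardinal $\kappa$.
At inaccessible cardinals, Rudin's theorem has a counterpart.

\begin{fact}[Kellner-Shelah \cite{KS}; see also \cite{SS15,KLS}]\label{inacc}
If $\kappa$ is strongly inaccessible and $2^\kappa=\kappa^+$, then $\pw(\kappa)/[\kappa]^{<\kappa}$ has a nowhere trivial automorphism.
\end{fact}

At successor cardinals, the known results come from forcing axioms.
Under Martin's axiom, all automorphisms of $\pw(\kappa)/[\kappa]^{<\kappa}$ are trivial whenever $\kappa<2^{\aleph_0}$ is regular and uncountable
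(see Larson and McKenney \cite{LM} for $\kappa=\omega_1$, and Kellner, Latif and Shelah \cite{KLS} for the general case).
This leaves two problems, already for $\kappa=\omega_1$.
The first, raised in \cite{LM} for the ideal of countable sets, is whether a nontrivial automorphism can exist at all.
The second is whether Fact~\ref{inacc} extends to successor cardinals.
We answer the first in the affirmative and the second in the negative. The latter answer is:

\begin{thma} Assume $V=L$, and let $\kappa$ be a regular uncountable cardinal.
Then all automorphisms of $\pw(\kappa)/[\kappa]^{<\kappa}$ are trivial iff $\kappa$ is a successor cardinal.
\end{thma}

The successor case has nothing to do with the particular choice of the ideal.
It is an instance of the following rigidity theorem.

\begin{thmb} Assume $V=L$. Suppose that $I,J$ are ideals over a regular uncountable cardinal $\kappa$,
and that $\pi:\pw(\kappa)/I\rightarrow\pw(\kappa)/J$ is an isomorphism.
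\begin{enumerate}[(1)]
\item If $\kappa$ is a successor cardinal and $I,J$ are $\kappa$-complete, then $\pi$ is trivial.
\item If $I,J$ are normal, then $I=J$ and $\pi$ is the identity.
\end{enumerate}
\end{thmb}

\begin{uremark}
Fernandes, Moreno and Rinot \cite{FMR} proved that in $L$, for all stationary $S,S'\s\kappa$,
inclusion modulo nonstationary over $S$ is Lipschitz reducible to inclusion modulo nonstationary over $S'$.
So the posets $\pw(S)/\ns_\kappa$ all embed into one another.
By Clause~(2), each of them is rigid, and two of them are isomorphic only when $S\sd S'$ is nonstationary.
Earlier rigidity theorems for normal ideals, such as those of \cite{Larson,CE}, concern precipitous ideals, of which $L$ has none.
\end{uremark}

Rigidity propagates to larger underlying sets.
Shelah and Stepr\=ans \cite{SS16} proved that, for $\lambda>2^{\aleph_0}$ below the first inaccessible,
every automorphism of $\pw(\lambda)/[\lambda]^{<\omega}$ is trivial off a set of size $2^{\aleph_0}$.
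In $L$, we reduce the exceptional set to a countable one, which is optimal by Rudin's theorem.

\begin{thmc} Assume $V=L$.
\begin{enumerate}[(1)]
\item If $\nu$ is a successor cardinal, $\lambda\ge\nu$, and no cardinal in $(\nu,\lambda]$ is inaccessible,
then every automorphism of $\pw(\lambda)/[\lambda]^{<\nu}$ is trivial.
\item If $\lambda$ is an uncountable cardinal below the first inaccessible (if there is one),
then every automorphism of $\pw(\lambda)/[\lambda]^{<\omega}$ is trivial on a cocountable set.
\end{enumerate}
\end{thmc}

Our use of local models parallels that of \cite{FMR}.
There, a small model $N_\alpha$ is attached to each ordinal $\alpha$ in such a way that second-order truth reflects to these models,
and a reduction is then computed at the coordinate $\alpha$ by consulting $N_\alpha$.
To prove reflection, following Devlin \cite{Devlin}, one builds a canonical $\omega$-tower of models and collapses it.
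The collapse is then identified from a single ordinal, because any taller model would see the tower.

We use a similar mechanism to obstruct maps, rather than to construct them.
In Section~2, we show that a parameter-free third-order property of $\alpha$ can be read off a model $N_{\delta_\alpha}$,
where $\delta_\alpha$ is the supremum of the values at $\alpha$ of countably many definable functions.
In Section~3, we show that an isomorphism respects all such local computations.
The least counterexample to Theorem~B permutes the definable functions, so it preserves their supremum.
It therefore preserves the models $N_{\delta_\alpha}$, and this forces it to be trivial.

Finally, in Section~4, we solve the first problem.

\begin{thmd} Suppose that $\nu=\nu^{<\nu}$ is an infinite regular cardinal, and $\lambda\ge\nu$.
In the forcing extension by partial functions from $\lambda$ to $2$ of size ${<}\nu$,
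the algebra $\pw(\lambda)/[\lambda]^{<\nu}$ has a nowhere trivial automorphism of order $2$.
If $\lambda=\nu>\omega$, then it induces an automorphism of $\pw(\nu)/\ns_\nu$ other than the identity.
\end{thmd}

\section{Local models reflecting third-order formulas}

The principle $\dl^*_S(\Pi^1_2)$ of \cite{FMR} supplies models to which $\Pi^1_2$-sentences with arbitrary parameters reflect stationarily often.
In this section, we obtain a variation with a different trade-off.
We allow only small ordinal parameters and give up on stationarity.
In return, all formulas over $H_{\kappa^{++}}$ reflect, and we get an exact description of ordinals at which they do.

\begin{convention}
Throughout Sections 2 and 3, $\kappa$ is a regular uncountable cardinal.
For an infinite ordinal $\gamma$, we write $\gamma^+$ for $|\gamma|^+$.
$\zf^-$ stands for $\zf$, formulated with collection, minus the power-set axiom.
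A set is \emph{definable} iff it is an element of $H_{\kappa^{++}}$ that is definable in $\langle H_{\kappa^{++}},{\in}\rangle$ without parameters.
\end{convention}

The two clauses of Theorem~B will be handled together by means of the next notion.

\begin{defn} A \emph{gauge} is a function $\rho:\kappa\rightarrow\kappa$ of one of two kinds:
\begin{itemize}
\item[$\bullet$] the \emph{constant gauge} $\rho(\alpha):=\mu$, available when $\kappa=\mu^+$ for a cardinal $\mu$;
\item[$\bullet$] the \emph{diagonal gauge} $\rho(\alpha):=\max\{\alpha,\omega\}$.
\end{itemize}
Given a gauge $\rho$, we let $\mathbb H_\alpha:=H_{\rho(\alpha)^+}$ for all $\alpha<\kappa$.
\end{defn}

Fix a gauge $\rho$. Note that $\alpha<\rho(\alpha)^+\le\kappa$ for all $\alpha<\kappa$.
Also, $\kappa$ is the second largest cardinal of $H_{\kappa^{++}}$, so that $\kappa$ and $\rho$ are definable.

\begin{defn}\label{models}
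Let $\delta$ be an ordinal. If there is a largest $\beta>\delta$ such that
$$L_\beta\models\zf^-\ \&\ \delta\text{ is a cardinal},$$
then we let $N_\delta:=L_\beta$ for this $\beta$. Otherwise, $N_\delta$ is undefined.
\end{defn}

\begin{defn}
Let $\mathcal D$ denote the countable set of all definable functions in $\prod_{\alpha<\kappa}\rho(\alpha)^+$.
For every $\alpha<\kappa$, let
$$\delta_\alpha:=\sup\{F(\alpha)\mid F\in\mathcal D\}.$$
\end{defn}

Note that the identity function $\id:\kappa\rightarrow\kappa$ is in $\mathcal D$.
We now prove the reflection theorem.
Its second claim is the argument of \cite{Devlin} (compare \cite[\S2]{FMR}) described in the introduction,
which has its origin in the classical proof of $\diamondsuit^+$ in $L$.

\begin{thm}\label{reflection} Assume $V=L$. For every $\alpha<\kappa$:
\begin{enumerate}[(1)]
\item $F(\alpha)<\delta_\alpha<\rho(\alpha)^+$ for all $F\in\mathcal D$;
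\item $N_{\delta_\alpha}$ is defined, and belongs to $\mathbb H_\alpha$;
\item for every formula $\varphi(x)$ and every $\xi<\delta_\alpha$,
$$H_{\kappa^{++}}\models\varphi(\xi)\text{ iff }N_{\delta_\alpha}\models\varphi(\xi).$$
\end{enumerate}
\end{thm}
\begin{proof} Let $\alpha<\kappa$. Let $M$ be the set of elements of $H_{\kappa^{++}}=L_{\kappa^{++}}$ that are definable there from parameters in $\rho(\alpha)\cup\{\alpha\}$.
As $L_{\kappa^{++}}$ has a definable well-order, $M\prec L_{\kappa^{++}}$.
In addition, $|M|=|\rho(\alpha)|$, and $\rho(\alpha),\rho(\alpha)^+\in M$.

\begin{claim} $M\cap\rho(\alpha)^+=\delta_\alpha$, and Clause~(1) holds.
\end{claim}
\begin{proof} For every $\xi\in M\cap\rho(\alpha)^+$, $M$ contains a surjection from $\rho(\alpha)$ onto $\xi+1$.
As $\rho(\alpha)\s M$, it follows that $\delta:=M\cap\rho(\alpha)^+$ is a limit ordinal below $\rho(\alpha)^+$.
For every $F\in\mathcal D$, we have $F(\alpha)\in M$, so that $F(\alpha)<\delta$.

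Conversely, let $\xi<\delta$. Fix a formula $\psi$ and $s\in\rho(\alpha)^{<\omega}$ such that $\xi$ is the unique solution of $\psi(\cdot,s,\alpha)$ in $L_{\kappa^{++}}$.
For every $\gamma<\kappa$, let $F(\gamma)$ be the supremum of all $\zeta<\rho(\gamma)^+$ such that,
for some $t\in\rho(\gamma)^{<\omega}$, $\zeta$ is the unique solution of $\psi(\cdot,t,\gamma)$.
There are at most $|\rho(\gamma)|$ many such $\zeta$, so that $F(\gamma)<\rho(\gamma)^+$.
Thus $F\in\mathcal D$ and $\xi\le F(\alpha)$. Altogether, $\delta=\delta_\alpha$.
\end{proof}

By condensation, the Mostowski collapse of $M$ is $L_\beta$ for some $\beta<\rho(\alpha)^+$.
The collapsing map is the identity on $\delta_\alpha$, and it sends $\rho(\alpha)^+$ to $\delta_\alpha$.
So Clauses (2) and (3) follow from the next claim.

\begin{claim} $N_{\delta_\alpha}=L_\beta$.
\end{claim}
\begin{proof} By elementarity, $L_\beta$ is a model of $\zf^-$ in which $\delta_\alpha$ is a cardinal.
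Let $\gamma:=\max\{\rho(\alpha),\alpha+1\}$, so that $\omega\le\gamma<\delta_\alpha$.
Every element of $L_\beta$ is definable in $L_\beta$ from parameters below $\gamma$.
Now suppose that $\beta'>\beta$ and $L_{\beta'}\models\zf^-$.
Then $L_{\beta'}$ contains $L_\beta$ and its satisfaction relation, and hence it contains a surjection from $\omega\times\gamma^{<\omega}$ onto $L_\beta$.
Consequently, $\delta_\alpha$ is not a cardinal in $L_{\beta'}$.
\end{proof}
This finishes the proof of Theorem~\ref{reflection}.
\end{proof}

\begin{cor}\label{decode} Assume $V=L$. For every definable $A\s\kappa$, there is a formula $\chi(x,y)$ such that,
for all $\alpha<\kappa$ and $\xi<\delta_\alpha$,
$$\xi\in A\text{ iff }\mathbb H_\alpha\models\chi(\xi,\delta_\alpha).$$
\end{cor}
\begin{proof} Fix a formula $\varphi(x)$ defining membership in $A$ over $H_{\kappa^{++}}$.
Let $\chi(x,y)$ say that $N_y$ is defined and satisfies $\varphi(x)$.
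The property of $\beta$ displayed in Definition~\ref{models} is absolute to $\mathbb H_\alpha$.
So, by Theorem~\ref{reflection}(2), $\mathbb H_\alpha$ computes $N_{\delta_\alpha}$ correctly.
Now apply Theorem~\ref{reflection}(3).
\end{proof}

\section{Rigidity of quotients}

This section is devoted to Theorems A, B and C.
Its first ingredient is a \emph{transfer lemma}, provable in $\zfc$,
to the effect that an isomorphism cannot tell apart the two sides by any computation carried out inside the structures $\mathbb H_\alpha$.

All ideals are assumed to be proper. By a normal ideal over $\kappa$, we mean a $\kappa$-complete one that contains all bounded sets and is closed under diagonal unions.
We continue to work with a fixed gauge $\rho$, and we let $\Lambda:=\sup_{\alpha<\kappa}\rho(\alpha)$.

\begin{defn} An ideal $I$ over $\kappa$ \emph{fits} $\rho$ iff either $\rho$ is the constant gauge and $I$ is $\kappa$-complete,
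or $\rho$ is the diagonal gauge and $I$ is normal.
\end{defn}

\begin{lemma}\label{sups} Suppose that $I$ fits $\rho$.
\begin{enumerate}[(1)]
\item For every $i<\Lambda$, we have $i<\rho(\alpha)$ for $I$-almost all $\alpha$.
\item For every sequence $\langle A_i\mid i<\Lambda\rangle$ of subsets of $\kappa$, the class of the set
$\{\alpha<\kappa\mid\exists i<\rho(\alpha)\,(\alpha\in A_i)\}$ is the supremum of $\{[A_i]_I\mid i<\Lambda\}$ in $\pw(\kappa)/I$.
\end{enumerate}
\end{lemma}
\begin{proof} Clause~(1) is clear, and it implies that the class in Clause~(2) is an upper bound.
If $[B]_I$ is any upper bound, then $A_i\setminus B\in I$ for all $i<\Lambda$.
By $\kappa$-completeness or by normality, $\{\alpha<\kappa\mid\exists i<\rho(\alpha)\,(\alpha\in A_i\setminus B)\}$ is in $I$ as well.
\end{proof}

For a formula $\varphi$ of set theory and $F_1,\ldots,F_n\in\prod_{\alpha<\kappa}\mathbb H_\alpha$, denote
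$$\|\varphi(F_1,\ldots,F_n)\|:=\{\alpha<\kappa\mid\mathbb H_\alpha\models\varphi(F_1(\alpha),\ldots,F_n(\alpha))\}.$$

Letting a sufficiently complete homomorphism act on $2^\mu$-valued functions is a standard device.
It goes back to Sikorski \cite{Sikorski}, and is also behind the results of \cite{LM,KLS}.
What matters for us is that, for an \emph{isomorphism}, this action respects quantifiers.

\begin{prop}[Transfer lemma]\label{transfer} Suppose that $I$ and $J$ fit $\rho$, and that $\pi:\pw(\kappa)/I\rightarrow\pw(\kappa)/J$ is an isomorphism.
Then there is a binary relation $\rightsquigarrow$ over $\prod_{\alpha<\kappa}\mathbb H_\alpha$ such that:
\begin{enumerate}[(1)]
\item for every $F$, there are $F'$ and $F''$ with $F\rightsquigarrow F'$ and $F''\rightsquigarrow F$;
\item if $F\rightsquigarrow F'$, $G$ agrees with $F$ modulo $I$, and $G'$ agrees with $F'$ modulo $J$, then $G\rightsquigarrow G'$;
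\item if $F_1\rightsquigarrow F_1',\ldots,F_n\rightsquigarrow F_n'$, then, for every formula $\varphi$,
$$\pi([\,\|\varphi(F_1,\ldots,F_n)\|\,]_I)=[\,\|\varphi(F'_1,\ldots,F'_n)\|\,]_J;$$
\item $\rightsquigarrow$ is first-order definable over $H_{\kappa^{++}}$ from $\rho,I,J,\pi$, provided that $2^\kappa=\kappa^+$.
\end{enumerate}
\end{prop}
\begin{proof}
By an \emph{$m$-ary field}, we mean a function $R$ over $\kappa$ such that $R(\alpha)\s\rho(\alpha)^m$ for all $\alpha<\kappa$.
For $s\in\Lambda^m$, let $R_s:=\{\alpha<\kappa\mid s\in R(\alpha)\}$.
Say that an $m$-ary field $R$ \emph{corresponds to} an $m$-ary field $R'$ iff $\pi([R_s]_I)=[R'_s]_J$ for all $s\in\Lambda^m$.

Every field $R$ corresponds to some field $R'$.
Indeed, pick $B_s\in\pi([R_s]_I)$ for each $s$, and let $R'(\alpha):=\{s\in\rho(\alpha)^m\mid\alpha\in B_s\}$.
By Lemma~\ref{sups}(1), $[R'_s]_J=[B_s]_J$.
Using $\pi^{-1}$, we likewise see that, for every field $R'$, some field corresponds to $R'$.

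For a second-order formula $\psi$ in the language $\{<\}$, a tuple $s$ of ordinals below $\Lambda$, and a tuple of fields $\vec R$,
let $T(\psi,s,\vec R)$ be the set of all $\alpha<\kappa$ such that the entries of $s$ are below $\rho(\alpha)$, and
$$\langle\rho(\alpha),{<}\rangle\models\psi(s,\vec R(\alpha)).$$

\begin{claim}\label{second} If the entries of $\vec R$ correspond to those of $\vec R'$, then
$$\pi([T(\psi,s,\vec R)]_I)=[T(\psi,s,\vec R')]_J.$$
\end{claim}
\begin{proof} We argue by induction on $\psi$. For atomic formulas and for the connectives, this follows from Lemma~\ref{sups}(1) and the definition of correspondence.

$\br$ Suppose that $\psi$ is $\exists x\,\psi_0$, for an individual variable $x$.
By Lemma~\ref{sups}(2), $[T(\psi,s,\vec R)]_I$ is the supremum of $\{[T(\psi_0,s{}^\frown i,\vec R)]_I\mid i<\Lambda\}$,
and the same is true with $\vec R'$ and $J$. Being an isomorphism, $\pi$ preserves suprema.

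$\br$ Suppose that $\psi$ is $\exists X\,\psi_0$, for a relation variable $X$.
By choosing a witness at each $\alpha$ at which there is one, we get a field $Q$ with $T(\psi,s,\vec R)=T(\psi_0,s,\vec R{}^\frown Q)$.
Let $Q$ correspond to $Q'$. Then
$$\pi([T(\psi,s,\vec R)]_I)=[T(\psi_0,s,\vec R'{}^\frown Q')]_J\le[T(\psi,s,\vec R')]_J.$$
For the reverse inequality, choose witnesses for $\vec R'$ instead, and take a field that corresponds to the resulting one.
\end{proof}

Next, we recall the usual interpretation of $H_{\gamma^+}$ in the second-order theory of an infinite ordinal $\gamma$.
A \emph{code} is a well-founded relation $E\s\gamma\times\gamma$.
It codes the set $v_E(0)$, where $v_E(i):=\{v_E(j)\mid j\mathrel{E}i\}$.
The sets that have a code are exactly the elements of $H_{\gamma^+}$.
Being a code is a second-order property.
For codes $E$ and $\bar E$, the relation $\{(i,j)\mid v_E(i)=v_{\bar E}(j)\}$ is the unique $Z\s\gamma\times\gamma$ with the following property:
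$(i,j)\in Z$ iff every $E$-predecessor of $i$ is $Z$-related to some $\bar E$-predecessor of $j$, and vice versa.
Hence, equality and membership between coded sets are second-order properties of the codes.
Therefore, for every formula $\varphi$ of set theory, there is a second-order formula $\varphi^*$, independent of $\gamma$, such that
$$H_{\gamma^+}\models\varphi(x_1,\ldots,x_n)\text{ iff }\langle\gamma,{<}\rangle\models\varphi^*(E_1,\ldots,E_n)$$
whenever $E_1,\ldots,E_n$ code $x_1,\ldots,x_n$.

Now, let $F\rightsquigarrow F'$ iff there is a binary field $E$ that corresponds to a binary field $E'$, such that:
\begin{itemize}
\item[$\bullet$] $E(\alpha)$ codes $F(\alpha)$ for $I$-almost all $\alpha$, and
\item[$\bullet$] $E'(\alpha)$ codes $F'(\alpha)$ for $J$-almost all $\alpha$.
\end{itemize}
Clause~(2) is immediate. So is Clause~(4), since $2^\kappa=\kappa^+$ puts $I,J,\pi$ in $H_{\kappa^{++}}$.
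Clause~(3) is Claim~\ref{second} applied to $\varphi^*$.
For Clause~(1), given $F$, pick a field $E$ such that $E(\alpha)$ codes $F(\alpha)$ for all $\alpha$, and let $E$ correspond to $E'$.
By Claim~\ref{second}, $E'(\alpha)$ is a code for $J$-almost all $\alpha$.
Let $F'(\alpha)$ be the coded set for these $\alpha$, and let it be $0$ otherwise. Then $F\rightsquigarrow F'$.
The function $F''$ is obtained symmetrically.
\end{proof}

We arrive at the core of the paper.

\begin{thm}\label{main} Assume $V=L$. Suppose that $I$ and $J$ fit $\rho$, and that $\pi:\pw(\kappa)/I\rightarrow\pw(\kappa)/J$ is an isomorphism.
Then there is a function $f:\kappa\rightarrow\kappa$ such that $\pi([A]_I)=[f^{-1}[A]]_J$ for all $A\s\kappa$.
\end{thm}
\begin{proof} Suppose not. As $\gch$ holds, all counterexamples $(I,J,\pi)$ belong to $H_{\kappa^{++}}$,
and this structure correctly evaluates whether a triple is a counterexample.
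Let $(I,J,\pi)$ be the $<_L$-least one. Then $I$, $J$ and $\pi$ are definable,
and hence so is the relation $\rightsquigarrow$ of Proposition~\ref{transfer}.
In what follows, Clauses (1)--(3) are those of that proposition.

\begin{claim}\label{permute} For every $F\in\mathcal D$, there are $F',F''\in\mathcal D$ such that $F\rightsquigarrow F'$ and $F''\rightsquigarrow F$.
\end{claim}
\begin{proof} By Clause~(1), there is some $G$ with $F\rightsquigarrow G$.
By Clause~(3), $G(\alpha)$ is an ordinal for $J$-almost all $\alpha$.
So, by Clause~(2), there is $F'\in\prod_{\alpha<\kappa}\rho(\alpha)^+$ with $F\rightsquigarrow F'$.
The $<_L$-least such $F'$ is definable. The argument for $F''$ is the same.
\end{proof}

Let $d$ denote the function $\alpha\mapsto\delta_\alpha$.
By Theorem~\ref{reflection}(1), $d\in\prod_{\alpha<\kappa}\mathbb H_\alpha$.

\begin{claim}\label{fixed} $d\rightsquigarrow d$.
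\end{claim}
\begin{proof} As in the preceding proof, fix ordinal-valued functions $d'$ and $d''$ with $d\rightsquigarrow d'$ and $d''\rightsquigarrow d$.
Let $F\in\mathcal D$. By Claim~\ref{permute}, pick $F''\in\mathcal D$ with $F''\rightsquigarrow F$.
Since $F''(\alpha)<d(\alpha)$ for all $\alpha$, Clause~(3) implies that $F(\alpha)<d'(\alpha)$ for $J$-almost all $\alpha$.
As $\mathcal D$ is countable and $J$ is $\sigma$-complete, the definition of $\delta_\alpha$ yields that
$$d(\alpha)\le d'(\alpha)\text{ for }J\text{-almost all }\alpha.$$
By the symmetric argument, $d(\alpha)\le d''(\alpha)$ for $I$-almost all $\alpha$.
Applying Clause~(3) to the latter inequality, with $d\rightsquigarrow d'$ and $d''\rightsquigarrow d$, we get that
$$d'(\alpha)\le d(\alpha)\text{ for }J\text{-almost all }\alpha.$$
So $d'$ agrees with $d$ modulo $J$, and the claim follows from Clause~(2).
\end{proof}

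By Claim~\ref{permute}, fix $f\in\mathcal D$ such that $\id\rightsquigarrow f$. Note that $f$ is a function from $\kappa$ to $\kappa$.
As $(I,J,\pi)$ is a counterexample, we may let $A$ be the $<_L$-least subset of $\kappa$ for which $\pi([A]_I)\neq[f^{-1}[A]]_J$.
Then $A$ is definable, so let $\chi$ be the formula given by Corollary~\ref{decode}.
For every $\alpha<\kappa$, both $\alpha$ and $f(\alpha)$ are below $\delta_\alpha$, by Theorem~\ref{reflection}(1). Therefore,
$$\|\chi(\id,d)\|=A\quad\text{and}\quad\|\chi(f,d)\|=f^{-1}[A].$$
But $\id\rightsquigarrow f$ and $d\rightsquigarrow d$, so Clause~(3) gives $\pi([A]_I)=[f^{-1}[A]]_J$, contrary to the choice of $A$.
\end{proof}

To turn $f$ into a bijection, we use the three-sets lemma.

\begin{fact}[Kat\v etov \cite{Katetov}]\label{three} For every function $h:X\rightarrow X$,
the set $\{x\in X\mid h(x)\neq x\}$ is the union of three sets $A$, each satisfying $A\cap h^{-1}[A]=\emptyset$.
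\end{fact}

We can now derive Theorem~B.

\begin{cor}\label{corb} Assume $V=L$, and let $\pi:\pw(\kappa)/I\rightarrow\pw(\kappa)/J$ be an isomorphism.
\begin{enumerate}[(1)]
\item If $\kappa$ is a successor cardinal and $I,J$ are $\kappa$-complete, then $\pi$ is trivial.
\item If $I,J$ are normal, then $I=J$ and $\pi$ is the identity.
\end{enumerate}
\end{cor}
\begin{proof} Use the constant gauge for Clause~(1), and the diagonal gauge for Clause~(2).
Theorem~\ref{main}, applied to $\pi$ and to $\pi^{-1}$, provides $f,g:\kappa\rightarrow\kappa$ such that, for all $A\s\kappa$,
$$\pi([A]_I)=[f^{-1}[A]]_J\quad\text{and}\quad\pi^{-1}([A]_J)=[g^{-1}[A]]_I.$$
Then $A\sd(g\circ f)^{-1}[A]\in J$ for all $A\s\kappa$.
So, by Fact~\ref{three}, $Y:=\{\alpha<\kappa\mid g(f(\alpha))=\alpha\}$ contains $J$-almost all $\alpha$.
Let $X:=\{\beta<\kappa\mid f(g(\beta))=\beta\}$.
Then $e:=g\restriction X$ is a bijection from $X$ to $Y$, and $e[A]=Y\cap f^{-1}[A]$ for all $A\s\kappa$.
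Thus, $e$ witnesses that $\pi$ is trivial.

Suppose now that $I$ and $J$ are normal.
For every $i<\kappa$, we have $\{i\}\in I$, and hence $f^{-1}[\{i\}]\in J$.
By the normality of $J$, then, $f(\alpha)\ge\alpha$ for $J$-almost all $\alpha$.
Likewise, $B:=\{\beta<\kappa\mid g(\beta)<\beta\}$ is in $I$, so that $f^{-1}[B]\in J$.
For every $\alpha\in Y\setminus f^{-1}[B]$, we have $\alpha=g(f(\alpha))\ge f(\alpha)$.
Altogether, $f$ agrees with the identity modulo $J$, meaning that $\pi([A]_I)=[A]_J$ for all $A\s\kappa$.
In particular, $I=J$.
\end{proof}

Theorem~A follows from Corollary~\ref{corb}(1) and Fact~\ref{inacc}, since in $L$ every uncountable regular limit cardinal is strongly inaccessible.

\medskip

For Theorem~C, we need a gluing lemma. Arguments of this kind were used by Shelah and Stepr\=ans in \cite{SS16}.

\begin{convention}
For the rest of this section, $\nu$ is an infinite regular cardinal, $\lambda\ge\nu$ is a cardinal, and $A=^*B$ means that $|A\sd B|<\nu$.
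Given an automorphism $\pi$ of $\pw(\lambda)/[\lambda]^{<\nu}$, we fix maps $\Phi,\Psi:\pw(\lambda)\rightarrow\pw(\lambda)$
such that $\pi([A])=[\Phi(A)]$ and $\pi^{-1}([A])=[\Psi(A)]$ for all $A\s\lambda$.
\end{convention}

\begin{lemma}\label{glue} Assume $\gch$, and let $\pi$ be an automorphism of $\pw(\lambda)/[\lambda]^{<\nu}$.
\begin{enumerate}[(1)]
\item If $|A|\ge\nu$, then $|\Phi(A)|=|\Psi(A)|=|A|$.
In particular, $\Phi$ induces an automorphism of $\pw(\lambda)/[\lambda]^{<\theta}$ for every cardinal $\theta\in[\nu,\lambda]$.
\item Suppose that $\theta>\nu$ is regular, and that $e$ is an injection from a subset of $\lambda$ into $\lambda$ satisfying $|\Phi(A)\sd e[A]|<\theta$ for all $A\s\lambda$.
Then there is $Z\in[\lambda]^{<\theta}$ such that $\pi$ is trivial on $\lambda\setminus Z$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) If $|A|\ge\nu$, then there are exactly $2^{|A|}$ many classes below $[A]$.
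So $2^{|\Phi(A)|}=2^{|\Psi(A)|}=2^{|A|}$, and we may appeal to $\gch$.

(2) Let $Z_0:=\lambda\setminus\dom(e)$. As $e[Z_0]=\emptyset$, Clause~(1) implies that $|Z_0|<\theta$.
Call a set $a\s\dom(e)$ \emph{bad} iff $|a|=\nu$ and $\Phi(a)\cap e[a]=^*\emptyset$.

\begin{claim} If $A\s\dom(e)$ and $\Phi(A)\neq^*e[A]$, then $A$ has a bad subset.
\end{claim}
\begin{proof} There are two cases:

$\br$ If $\Phi(A)\setminus e[A]$ has a subset $b$ of size $\nu$, then let $a:=A\cap\Psi(b)$.
As $\Phi(a)=^*b$, the set $a$ is bad.

$\br$ Otherwise, there is $a\s A$ of size $\nu$ such that $e[a]$ is disjoint from $\Phi(A)$.
As $\Phi(a)\setminus\Phi(A)=^*\emptyset$, the set $a$ is bad.
\end{proof}

Suppose that the conclusion fails. By the claim, every set in $[\lambda]^{<\theta}$ is then disjoint from some bad set.
We construct $\langle(a_\xi,b_\xi)\mid\xi<\theta\rangle$ by recursion.
At stage $\xi$, let $U_\xi:=\bigcup_{\eta<\xi}(b_\eta\cup e[a_\eta])$, which is of size ${<}\theta$.
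Pick a bad set $a_\xi$ disjoint from $e^{-1}[U_\xi]\cup\Psi(U_\xi)$, and let
$$b_\xi:=\Phi(a_\xi)\setminus(U_\xi\cup e[a_\xi]).$$
Then $b_\xi=^*\Phi(a_\xi)$, so that $|b_\xi|=\nu$.

Let $A:=\bigcup_{\xi<\theta}a_\xi$.
By the construction, the sets $b_\xi$ are pairwise disjoint, and all of them are disjoint from $e[A]$.
On the other hand, $b_\xi\setminus\Phi(A)=^*\emptyset$ for every $\xi<\theta$.
Therefore, $|\Phi(A)\setminus e[A]|\ge\theta$, contradicting the hypothesis on $e$.
\end{proof}

Theorem~C is the next statement.

\begin{thm}\label{larger} Assume $V=L$.
\begin{enumerate}[(1)]
\item If $\nu$ is a successor cardinal and no cardinal in $(\nu,\lambda]$ is inaccessible,
then every automorphism of $\pw(\lambda)/[\lambda]^{<\nu}$ is trivial.
\item If no cardinal in $(\omega,\lambda]$ is inaccessible and $\lambda>\omega$,
then every automorphism of $\pw(\lambda)/[\lambda]^{<\omega}$ is trivial on a cocountable set.
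\end{enumerate}
\end{thm}
\begin{proof} (1) We use induction on $\lambda$, the case $\lambda=\nu$ being covered by Corollary~\ref{corb}(1).
Suppose that $\lambda>\nu$, and let $\pi$ be an automorphism.
By Lemma~\ref{glue}(1) and the induction hypothesis, $\pi$ is trivial on every set of size ${<}\lambda$.

It suffices to find a regular $\theta\in(\nu,\lambda]$ and an injection $e$ as in Lemma~\ref{glue}(2).
Indeed, $\pi$ is then trivial on $Z$ and on $\lambda\setminus Z$, for some $Z\in[\lambda]^{<\lambda}$.
The images of the two witnessing injections have fewer than $\nu$ common points, and after discarding these, their union witnesses that $\pi$ is trivial.

$\br$ Suppose that $\lambda$ is a successor cardinal, and let $\theta:=\lambda$.
By Corollary~\ref{corb}(1), the automorphism of $\pw(\lambda)/[\lambda]^{<\lambda}$ induced by $\Phi$ is trivial.
Any witness $e$ to this is as sought.

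$\br$ Suppose that $\lambda$ is singular, and let $\theta:=\max\{\nu,\cf(\lambda)\}^+$.
Fix a partition $\langle X_i\mid i<\cf(\lambda)\rangle$ of $\lambda$ into sets of size ${<}\lambda$.
Let $e_i$ witness that $\pi$ is trivial on $X_i$, and put $Y_i:=\rng(e_i)$, so that $Y_i=^*\Phi(X_i)$.
Let $W_0$ be the set of points of $\lambda$ that belong to no $Y_i$, and let $W_1$ be the set of those that belong to more than one.
As $Y_i\cap Y_j=^*\emptyset$ for $i\neq j$, we have $|W_1|<\theta$.
As $\Psi(W_0)\cap X_i=^*\emptyset$ for all $i$, we have $|\Psi(W_0)|<\theta$, and hence $|W_0|<\theta$.

Let $e$ be the restriction of $\bigcup_{i<\cf(\lambda)}e_i$ to the points whose image is not in $W_1$. Then $e$ is injective.
For all $A\s\lambda$ and $i<\cf(\lambda)$,
$$\Phi(A)\cap Y_i=^*\Phi(A\cap X_i)=^*e_i[A\cap X_i],$$
and the last set agrees with $e[A]\cap Y_i$ outside of $W_1$.
Thus, $|\Phi(A)\sd e[A]|<\theta$, as sought.

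(2) Given an automorphism of $\pw(\lambda)/[\lambda]^{<\omega}$, the induced automorphism of $\pw(\lambda)/[\lambda]^{<\omega_1}$ is trivial by Clause~(1).
Apply Lemma~\ref{glue}(2) to a witness $e$, with $\nu:=\omega$ and $\theta:=\omega_1$.
\end{proof}

\section{Adding a nontrivial automorphism}

In $L$, the model $N_{\delta_\alpha}$ is determined by the ordinal $\delta_\alpha$.
In a Cohen extension, the corresponding model also depends on a piece of the generic object, and this piece can be altered.
We shall evaluate each name at the coordinate $\alpha$ using the generic object with its $\alpha$-th bit flipped.

Let $\Fn(\lambda,2,\nu)$ denote the poset of partial functions from $\lambda$ to $2$ of size ${<}\nu$, ordered by reverse inclusion.
Recall that if $\nu=\nu^{<\nu}$ is regular, then this poset is ${<}\nu$-closed and has the $\nu^+$-cc.
The following is Theorem~D.

\begin{thm}\label{cohen} Suppose that $\nu=\nu^{<\nu}$ is an infinite regular cardinal, $\lambda\ge\nu$,
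and $c:\lambda\rightarrow2$ is $\Fn(\lambda,2,\nu)$-generic over $V$.
In $V[c]$, there is a nowhere trivial automorphism $\pi$ of $\pw(\lambda)/[\lambda]^{<\nu}$ of order $2$.
If $\lambda=\nu>\omega$, then $\pi$ induces an automorphism of $\pw(\nu)/\ns_\nu$ other than the identity.
\end{thm}
\begin{proof} For a partial function $p$ from $\lambda$ to $2$ and $\alpha<\lambda$,
let $p^\alpha$ be obtained from $p$ by flipping its value at $\alpha$ if $\alpha\in\dom(p)$, and let $p^\alpha:=p$ otherwise.
The map $p\mapsto p^\alpha$ is an automorphism of $\Fn(\lambda,2,\nu)$, so that $c^\alpha$ is generic as well.
Write $\tau_c$ for the interpretation of a name $\tau$ by $c$.
For every name $\tau$ for a subset of $\lambda$, consider the name
$$\tau^*:=\{(\check\alpha,p)\mid\alpha<\lambda,\ p^\alpha\Vdash\check\alpha\in\tau\}.$$
For every generic $g:\lambda\rightarrow2$,
\begin{equation}\tag{$\star$}\label{flip}
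(\tau^*)_g=\{\alpha<\lambda\mid\alpha\in\tau_{g^\alpha}\}.
\end{equation}
In $V[c]$, define $\pi$ by letting $\pi([\tau_c]):=[(\tau^*)_c]$.

\begin{claim} $\pi$ is a well-defined automorphism, and $\pi\circ\pi$ is the identity.
\end{claim}
\begin{proof} Suppose that $s:=\tau_c\sd\sigma_c$ has size ${<}\nu$.
Then $s\in V$, and some condition $p\s c$ forces that $\tau\sd\sigma=\check s$.
For every $\alpha\notin s\cup\dom(p)$, we have $p\s c^\alpha$, and hence $\alpha\in\tau_{c^\alpha}$ iff $\alpha\in\sigma_{c^\alpha}$.
By \eqref{flip}, $(\tau^*)_c\sd(\sigma^*)_c$ has size ${<}\nu$. So $\pi$ is well-defined.

By applying \eqref{flip} to the canonical names for complements and intersections, we see that $\pi$ is a homomorphism.
As $(c^\alpha)^\alpha=c$ for all $\alpha$, two applications of \eqref{flip} give $(\tau^{**})_c=\tau_c$.
\end{proof}

Let $\Gamma:=c^{-1}[\{1\}]$. By \eqref{flip},
$$\pi([\Gamma])=[\lambda\setminus\Gamma]\quad\text{and}\quad\pi([B])=[B]\text{ for all }B\in\pw(\lambda)\cap V.$$

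\begin{claim}\label{split} Suppose that $e\in V[c]$ is an injection from a subset of $\lambda$ of size $\nu$ into $\lambda$, having no fixed points.
Then there is $B\in\pw(\lambda)\cap V$ such that $\{\alpha\in\dom(e)\cap B\mid e(\alpha)\notin B\}$ has size $\nu$.
\end{claim}
\begin{proof} By the $\nu^+$-cc, there is $X\s\lambda$ in $V$ of size $\nu$ such that $e\in V[c\restriction X]$.
Work in $V$. The poset $\mathbb Q:=\Fn(X,2,\nu)$ has size $\nu$, so we may list it as $\langle q_\xi\mid\xi<\nu\rangle$, with every condition appearing cofinally often.
Fix a $\mathbb Q$-name $\dot e$ for $e$ that is forced by the empty condition to satisfy the hypothesis of the claim.
By recursion on $\xi<\nu$, pick an extension $r_\xi$ of $q_\xi$ and two distinct ordinals $\alpha_\xi,\beta_\xi$ outside of $\{\alpha_\eta,\beta_\eta\mid\eta<\xi\}$,
such that $r_\xi$ forces that $\dot e(\check\alpha_\xi)=\check\beta_\xi$.
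Let $B:=\{\alpha_\xi\mid\xi<\nu\}$, and note that no $\beta_\xi$ is in $B$.
By density, $r_\xi\s c$ for cofinally many $\xi<\nu$, so that $B$ is as sought.
\end{proof}

\begin{claim} $\pi$ is nowhere trivial.
\end{claim}
\begin{proof} Suppose not. Then there are $Z\s\lambda$ of size $\nu$ and an injection $e:Z\rightarrow\lambda$ such that $\pi([A])=[e[A]]$ for all $A\s Z$.
By shrinking $Z$, we may assume that one of the following two cases holds:

$\br$ $e$ is the identity. Then $[Z\cap\Gamma]=\pi([Z\cap\Gamma])=[Z\setminus\Gamma]$.
As these two sets are disjoint, both have size ${<}\nu$, contradicting the fact that $|Z|=\nu$.

$\br$ $e$ has no fixed points. Let $B$ be given by Claim~\ref{split}.
Then $e[Z\cap B]\setminus B$ has size $\nu$, contradicting the fact that $[e[Z\cap B]]=\pi([Z\cap B])\le\pi([B])=[B]$.
\end{proof}

Finally, suppose that $\lambda=\nu>\omega$. Given a club $C\s\nu$ in $V[c]$, fix a name $\tau$ for $C$ that is forced by the empty condition to be a club.
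For club many $\alpha<\nu$, the condition $c\restriction\alpha$ forces that $\tau\cap\alpha$ is unbounded in $\alpha$, and hence that $\alpha\in\tau$.
As $c\restriction\alpha\s c^\alpha$, every such $\alpha$ is in $(\tau^*)_c$.
So the involution $\pi$ preserves the club filter, and it thus induces an automorphism of $\pw(\nu)/\ns_\nu$.
The latter maps the class of $\Gamma$ to its complement, so it is not the identity.
\end{proof}

\begin{cor}\label{indep} If $\zfc$ is consistent, then each of the following is independent of $\zfc+\gch$:
\begin{enumerate}[(1)]
\item all automorphisms of $\pw(\omega_1)/[\omega_1]^{<\omega_1}$ are trivial;
\item $\pw(\omega_1)/\ns_{\omega_1}$ is rigid;
\item every automorphism of $\pw(\omega_1)/[\omega_1]^{<\omega}$ is trivial on a cocountable set.
\end{enumerate}
\end{cor}
\begin{proof} All three hold in $L$, by Corollary~\ref{corb} and Theorem~\ref{larger}.
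By Theorem~\ref{cohen}, the first two fail after forcing over $L$ with $\Fn(\omega_1,2,\omega_1)$,
and the third fails after forcing over $L$ with $\Fn(\omega_1,2,\omega)$. Both posets preserve $\gch$.
\end{proof}

\section{Concluding remarks}

\begin{remark} For every successor cardinal $\kappa$, Jensen's $\diamondsuit_\kappa$ holds both in $L$ and in its extension by $\Fn(\kappa,2,\kappa)$.
So, in Theorems A and B, $V=L$ cannot be weakened to $\gch+\diamondsuit_\kappa$.
The proof of Theorem~\ref{main} uses more than the existence of models that guess sets.
It needs the assignment $\delta\mapsto N_\delta$ to be definable inside $\mathbb H_\alpha$, since the transfer lemma applies only to definable operations.
\end{remark}

\begin{remark} Theorem~\ref{cohen} includes the case $\lambda=\nu=\omega$.
As any nontrivial Cohen extension is an extension of an intermediate model by one Cohen real,
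$\pw(\omega)/[\omega]^{<\omega}$ has a nowhere trivial automorphism after adding any positive number of Cohen reals to any ground model.
The existence of a nontrivial automorphism after adding $\aleph_2$ Cohen reals to a model of $\ch$ is due to Shelah and Stepr\=ans \cite{SS89}.
\end{remark}

By Fact~\ref{inacc}, the induction in the proof of Theorem~\ref{larger} cannot pass an inaccessible cardinal in the way it passes a successor.
We do not know whether the conclusion itself fails there.

\begin{question} Assume $V=L$, and let $\lambda$ be the first inaccessible cardinal.
Is every automorphism of $\pw(\lambda)/[\lambda]^{<\omega_1}$ trivial?
\end{question}

\end{document}
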